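\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=2.4cm,vmargin=2.9cm]{geometry}

\newcommand{\IMM}{\mathrm{IMM}}
\newcommand{\SAW}{\mathrm{SAW}}
\newcommand{\VP}{\mathrm{VP}}
\newcommand{\VNP}{\mathrm{VNP}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\e}{\mathbf{e}}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{The Limits of Depth Reduction at Every Depth\\ and in Every Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

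\begin{abstract}
Over $\Q$, every $n^{O(1)}$-variate polynomial of degree $d$ in $\VP$ has depth three circuits of size $n^{O(\sqrt d)}$. Chillara and Mukhopadhyay showed that this fails over fixed-size finite fields. We determine the cost of depth reduction at \emph{every} constant depth, for low degree polynomials and with no restriction on the circuits other than their depth. For $2\le d\le\sqrt{\log n}$, the smallest depth $\Gamma$ circuit for an entry of the product of $d$ generic $n\times n$ matrices has size
\[
n^{\Theta(d^{1/(\Gamma-1)})}\ \text{ in characteristic zero},\qquad
n^{\Theta(d^{1/\lfloor\Gamma/2\rfloor})}\ \text{ in any fixed positive characteristic}.
\]
The upper bounds hold for all of $\VP$. Over infinite fields we also determine the dependence on the characteristic. In the previous lower bounds for this polynomial, the power of $d$ was exponentially small in the depth.

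We also obtain an optimal depth hierarchy theorem in this range of degrees. Further, we give polynomials with polynomial size depth $\Gamma$ circuits over $\Q$ that need depth $2\Gamma-2$ for polynomial size in characteristic $p$. The lower bounds use the Euclidean pricing theorem for tensors from a recent preprint of OpenAI.
\end{abstract}

\section{Introduction}\label{sec:intro}

Gupta, Kamath, Kayal and Saptharishi \cite{gkks} discovered that depth three circuits over $\Q$ are very powerful. Their argument, applied to the depth four reduction of \cite{av,koi,tav}, turns a circuit of size $s\ge d$ for a polynomial of degree $d$ into a $\Sigma\Pi\Sigma$ circuit of size $s^{O(\sqrt d)}$.

Small finite fields admit no such reduction. Extending the method of Grigoriev and Karpinski \cite{gk}, Chillara and Mukhopadhyay \cite{cm} proved that over a fixed $\F_q$ with $q\ge3$, the iterated matrix multiplication polynomial $\IMM_{n,n}$ needs $\Sigma\Pi\Sigma$ circuits of size $2^{\Omega(n\log n)}$. (They asked whether the determinant does too. It does not, by a formula of Houston, Goucher and Johnston \cite{hgj}.) So at depth three the cost of depth reduction depends on the field. Grochow \cite{gro} asked what happens over $\overline{\F}_p$. These are the first cases of a general question.

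\begin{question}\label{q}
Fix a depth $\Gamma$ and a field. What is the smallest $E=E(d)$ such that all $n^{O(1)}$-variate polynomials of degree $d$ in $\VP$ have depth $\Gamma$ circuits of size $n^{O(E)}$?
\end{question}

Tight answers are known for some restricted circuits. These include homogeneous circuits of depth four \cite{flms,ks} and, in characteristic zero, of depth five \cite{oai5}. Strong bounds at all small depths are known for multilinear and set-multilinear formulas \cite{cls,kush}.

For unrestricted circuits, Limaye, Srinivasan and Tavenas \cite{lst} proved a lower bound of $n^{d^{\exp(-O(\Gamma))}}$ for $\IMM_{n,d}$ when $d$ is small compared to $\log n$. Their bound is tight at depth three in characteristic zero. Bhargav, Dutta and Saxena \cite{bds} improved the power of $d$ to about $\varphi^{-2\Delta}$, where $\Delta$ is the number of product layers and $\varphi$ is the golden ratio. Forbes \cite{forbes} extended these bounds to all fields. In the known upper bounds the power of $d$ is of order $1/\Gamma$, and there are barriers to closing this gap by the same method \cite{bds,lst22}.

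In November 2026, Anthropic \cite{cla} and OpenAI \cite{oaiperm} announced proofs that $\VP\ne\VNP$. Those lower bounds are for polynomials outside $\VP$, and so they do not limit depth reduction. We use a tool from this line of work, the Euclidean pricing theorem \cite{oai}, to answer Question~\ref{q} for low degree polynomials.

Let $p$ be the characteristic of $\F$, with the convention that $p=\infty$ in characteristic zero. For $\Gamma\ge3$ put
\begin{equation}\label{eq:E}
a=\Big\lfloor\frac\Gamma2\Big\rfloor,\qquad b=\Big\lfloor\frac{\Gamma-1}2\Big\rfloor,\qquad
E=E_{\Gamma,p}(d)=\max\Big\{d^{1/(\Gamma-1)},\ \big(d/p^{\,b}\big)^{1/a}\Big\}.
\end{equation}
Since $a+b=\Gamma-1$, the number $E$ is the positive solution of $E^a\min(E,p)^b=d$. We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\F$ be any field, $\Gamma\ge3$ and $2\le d\le\sqrt{\log n}$. Every depth $\Gamma$ circuit over $\F$ that computes $\IMM_{n,d}$ has size at least $n^{E/(224\,\Gamma^{3/2})}$.
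\end{theorem}

The exponent is matched for every polynomial in $\VP$. In characteristic zero the next theorem amounts to iterating \cite{gkks}. We prove it in order to get the dependence on $p$.

\begin{theorem}\label{thm:upper}
Let $\Gamma\ge3$, and let $f$ be a polynomial of degree $d\ge2$ with a circuit of size $s\ge d$. If $\F$ is infinite, then $f$ has a depth $\Gamma$ circuit of size $\Gamma s^{O(E)}$. Over any field, it has one of size $\Gamma s^{O(d^{1/a})}$.
\end{theorem}

For a prime $p$ we have $E\ge d^{1/a}/p$, so the two theorems give the following.

\begin{corollary}
Fix $\Gamma\ge3$ and let $2\le d\le\sqrt{\log n}$. The answer to Question~\ref{q} is $\Theta(d^{1/(\Gamma-1)})$ over every field of characteristic zero. It is $\Theta(d^{1/\lfloor\Gamma/2\rfloor})$ over every field, finite or infinite, of a fixed positive characteristic. Over infinite fields it is $\Theta(E_{\Gamma,p}(d))$ uniformly in $p$. In each case $\IMM_{n,d}$ attains the bound.
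\end{corollary}

\begin{center}
\begin{tabular}{l|ccccc}
depth & 3&4&5&6&7\\ \hline
characteristic $0$ & $d^{1/2}$&$d^{1/3}$&$d^{1/4}$&$d^{1/5}$&$d^{1/6}$\rule{0pt}{12pt}\\
fixed characteristic $p$ & $d$&$d^{1/2}$&$d^{1/2}$&$d^{1/3}$&$d^{1/3}$
\end{tabular}
\end{center}

Thus the contrast found in \cite{cm} persists at every depth, and the characteristic alone accounts for it. In characteristic zero every layer of the circuit helps. In characteristic $p$ only the product layers do.

The hard instances have small circuits of constant depth. So removing a single layer can cost as much as reducing from unbounded depth. The next theorem is an optimal form of the depth hierarchy theorem of \cite{lst}; see \cite{cels} for the multilinear analogue.

\begin{theorem}\label{thm:hier}
Fix $\Gamma\ge3$ and a field $\F$. Suppose that $\F$ has characteristic zero or that $\Gamma$ is odd. There is an explicit family of polynomials of degree $d=\Theta(\sqrt{\log n})$ that has depth $\Gamma+1$ circuits of size $n^{O(1)}$ and needs depth $\Gamma$ circuits of size $n^{\Omega(E)}$.
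\end{theorem}

The same polynomials show that a change of characteristic can nearly double the depth. So can homogenization, as it does in the construction of \cite{lst}.

\begin{theorem}\label{thm:sep}
Fix $\Gamma\ge3$ and a prime $p$. There is an explicit family of polynomials with coefficients $0$ and $1$ that has polynomial size circuits of depth $\Gamma$ over $\Q$, and polynomial size homogeneous formulas of depth $2\Gamma-2$ over every field. At depth $2\Gamma-3$, it needs superpolynomial size over every field of characteristic $p$. It also needs superpolynomial size for homogeneous circuits of that depth over every field.
\end{theorem}

We note two limitations. Our lower bounds depend on the pricing theorem, stated below as Theorem~\ref{thm:price}, which so far has appeared only as a preprint. They also require low degree, as those of \cite{lst,bds,forbes} do, and so they do not contain the result of \cite{cm}, where $d=n$.

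\subsection*{Proof Idea}

Following \cite{lst,forbes}, we look at the set-multilinear components of the gates. On these components a product gate acts like two layers of products. We observe that in characteristic $p$ the inner layer has fan-in at most $p$. Now fix a parameter $k$. If no product multiplies the degree by more than $k$, then the circuit reaches degree at most $k^a\min(k,p)^b$, which explains \eqref{eq:E}. An output of larger degree therefore lies in the ideal generated by a few \emph{fragmented} products. Such a product has degree more than $kt$ and factors of degree at most $t$, where $t$ is one of fewer than $\Gamma$ \emph{scales}.

A single scale can be handled with the lopsided weights of \cite{lst}. One weights the variable sets so that every small group of them is unbalanced. The loss in earlier work comes from making one weight function serve all scales, because a factor can cancel the imbalance meant for one scale against that meant for another. We give each scale its own coordinate. The imbalance of a factor is then a vector, and different scales cannot cancel.

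The difficulty is that each coordinate now calls for a different flattening, and matrix rank cannot combine them. The pricing theorem can. It measures tensors whose indices are placed in Euclidean space, and it behaves well under sums. We place the indices of each scale on an axis of their own. Then every fragmented product has a price well below that of the hard polynomial.

\section{Organization}

Section~\ref{sec:prelim} fixes the model, states the results that we quote, and defines the polynomial families. Section~\ref{sec:circuits} decomposes small depth circuits into fragmented products. Section~\ref{sec:cuts} shows that these products give unbalanced cuts of our polynomial family. Section~\ref{sec:pricing} proves Theorem~\ref{thm:main}. Section~\ref{sec:upper} proves Theorems~\ref{thm:upper}, \ref{thm:hier} and~\ref{thm:sep}, and Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

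Logarithms are to base two, except in the proof of Lemma~\ref{lem:bm}.

\subsubsection*{Arithmetic Circuits}

A \emph{depth $\Gamma$ circuit} has variables and constants in layer $0$, and gates in layers $1,\dots,\Gamma$. Each gate takes its inputs from the layer below. Layers of sum gates and product gates alternate, and the output is a sum gate in layer $\Gamma$. A sum gate computes any affine combination of its inputs. Fan-in and fan-out are unbounded, and the \emph{size} is the number of edges. Thus depth three means $\Sigma\Pi\Sigma$ and depth four means $\Sigma\Pi\Sigma\Pi$. There are $a$ product layers, and $b$ of them lie above a sum layer. A circuit is \emph{homogeneous} if every gate computes a homogeneous polynomial.

For the upper bounds we use the normal form of Valiant, Skyum, Berkowitz and Rackoff, in the version used in \cite{cksv}.

\begin{theorem}[\cite{vsbr}]\label{thm:vsbr}
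Let $f$ have degree $d$ and a circuit of size $s\ge d$. There is a set $\G$ of $s_0=s^{O(1)}$ homogeneous polynomials that contains the homogeneous components of $f$ and has the following property. Every $g\in\G$ of degree $h\ge2$ is a linear combination of at most $s_0$ products, each of at most five members of $\G$, whose degrees are at most $h/2$ and sum to $h$.
\end{theorem}

\subsubsection*{Set-Multilinear Components}

Let the variables be partitioned into sets $X_1,\dots,X_d$. A polynomial is \emph{set-multilinear over} $S\subseteq[d]$ if each of its monomials is a product of one variable from each $X_i$ with $i\in S$. For any polynomial $g$, let $g_S$ be the part of $g$ that is set-multilinear over $S$. Then $g_\emptyset$ is the constant term, and
\[
(gh)_S=\sum_{C\subseteq S}g_C\,h_{S\setminus C}.
\]
If $g$ is set-multilinear over $[d]$, let $\rank_U(g)$ be the least $r$ such that $g=\sum_{c=1}^rA_cB_c$, where the $A_c$ are set-multilinear over $U$ and the $B_c$ over $[d]\setminus U$. We write $\sigma\vdash S$ when $\sigma$ is a partition of $S$ into nonempty blocks.

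\subsubsection*{Euclidean Prices}

A \emph{placed tensor} is a tensor over $\F$ together with a point of $\R^m$ for each of its indices, called the \emph{site} of that index. Several indices may share a site. For a finite nonempty set $Y\subset\R^m$, let
\[
\delta(Y)=\sqrt{2\pi}\;\mathbb E\max_{y\in Y}\langle \xi,y\rangle,
\]
where $\xi$ is a standard Gaussian vector. We use the pricing theorem in the form recorded by Raz \cite[Theorems 1 and 2]{raz}.

\begin{theorem}[{\cite[Theorem 1.1]{oai}}]\label{thm:price}
For every field $\F$ and every $m\ge1$, there is a function $H$ on placed tensors, called the \emph{price}, with the following properties. It is finite on nonzero tensors and equals $-\infty$ on zero tensors.
\begin{enumerate}
\item If $T$ and $T'$ have disjoint sets of indices, then $H(T\otimes T')=H(T)+H(T')$.
\item The price does not increase if, at each site, a linear map is applied to the tensor product of all the factors at that site. Adding or deleting a factor of dimension one does not change the price.
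\item The $q\times q$ identity matrix, with its two indices at distinct sites $y$ and $y'$, has price $\|y-y'\|\log q$.
\item If $T_1,\dots,T_M$ have the same format and the same placement, with set of sites $Y$, then
\[
H(T_1+\dots+T_M)\le\max_jH(T_j)+\delta(Y)\log M.
\]
\end{enumerate}
\end{theorem}

\subsection{The Polynomial Families}

\subsubsection*{The Iterated Matrix Multiplication Polynomial}

The polynomial $\IMM_{n,d}$ is the $(1,1)$ entry of the product of $d$ matrices of size $n\times n$ whose entries are distinct variables. It has circuits of size $O(n^2d)$. For $d\ge2$ it depends on at least $n$ variables, so every circuit for it has size at least $n$.

\subsubsection*{The Sawtooth Polynomial}

Let $\T=\{t_1<\dots<t_m\}$ be a set of positive integers, called \emph{scales}, each of which divides the next. Let $d$ be a multiple of $2t_m$, and assume that $w:=\log n\ge d^2$. For $t\in\T$ put $\omega_t=\lfloor w/(2mt)\rfloor$. Since $2mt\le 2t_m^2\le w$, we have
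\begin{equation}\label{eq:omega}
\frac{w}{4m}\le t\,\omega_t\le\frac{w}{2m}.
\end{equation}

We define a directed multigraph on $[d]$, whose edges we call \emph{wires}. For each $t\in\T$ and each $i\in[d]$ that is not divisible by $2t$, there is a wire of scale $t$. Its tail is $i$, and its head is the next multiple of $2t$. A \emph{labelling} gives each wire of scale $t$ a string in $\{0,1\}^{\omega_t}$. The set $X_i$ has a variable $x_{i,\beta}$ for each labelling $\beta$ of the wires incident to $i$. Define
\[
\SAW_{n,d,\T}=\sum_{\alpha}\ \prod_{i=1}^d x_{i,\alpha|_i},
\]
where $\alpha$ runs over the labellings of all wires and $\alpha|_i$ is its restriction to the wires at $i$. By \eqref{eq:omega}, $|X_i|\le n$. The number of wires of scale $t$ that pass from $[i]$ to its complement is $i\bmod 2t$, which explains the name.

\begin{prop}\label{prop:saw}
The following hold over every field.
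\begin{enumerate}
\item For every $d'\ge d$, $\SAW_{n,d,\T}$ is obtained from $\IMM_{n,d'}$ by substituting variables and constants.
\item $\SAW_{n,d,\T}$ has a homogeneous formula of depth $2m+2$ and size $O(mdn)$, whose product gates have fan-in at most $d$.
\end{enumerate}
\end{prop}

\begin{proof}
For $0\le i\le d$, let $\Lambda_i$ be the set of labellings of the wires from $[i]$ to its complement. By \eqref{eq:omega}, $|\Lambda_i|\le n$, and $|\Lambda_0|=|\Lambda_d|=1$. Identify $\Lambda_i$ with an initial segment of $[n]$. If $\beta\in\Lambda_{i-1}$ and $\beta'\in\Lambda_i$ agree on their common wires, they determine a labelling $\gamma$ of the wires at $i$. In that case set entry $(\beta,\beta')$ of the $i$th matrix to $x_{i,\gamma}$. Set its other entries to zero, and set the last $d'-d$ matrices to the identity. This proves the first claim.

For the second, cut $[d]$ into consecutive intervals of length $2t_j$, called $j$-intervals. The $0$-intervals are the single points. Each wire of scale $t_j$ lies inside a $j$-interval, and each $j$-interval is a union of $(j-1)$-intervals.

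Let $I$ be a $j$-interval, and let $\alpha$ label the wires of scale greater than $t_j$ that touch $I$. (For $j=0$ this means all wires at the point.) Let $P_{I,\alpha}$ be the sum, over the labellings of the other wires in $I$, of the product of the corresponding variables from the sets $X_i$, $i\in I$. For $j=0$ this is a variable. For $j\ge1$,
\[
P_{I,\alpha}=\sum_\beta\prod_{I'}P_{I',(\alpha,\beta)}.
\]
Here $I'$ runs over the $(j-1)$-intervals in $I$, and $\beta$ runs over the at most $n^{1/m}$ labellings of the wires of scale $t_j$ in $I$. Finally, $\SAW_{n,d,\T}$ is the product of the $P_I$ over the $m$-intervals $I$. With a sum gate of fan-in one on top, this formula has depth $2m+2$ and at most $dn$ leaves.
\end{proof}

\section{The Set-Multilinear Components of Small Depth Circuits}\label{sec:circuits}

Throughout this section, $k\ge2$ is an integer and $\kappa=\min(k,p)$.

\begin{definition}
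A polynomial is \emph{$t$-fragmented} if it has the form $\prod_{B\in\sigma}g^{(B)}$, where
\begin{itemize}
\item $\sigma$ is a family of pairwise disjoint nonempty subsets of $[d]$,
\item each $B\in\sigma$ has size at most $t$, and the sizes sum to more than $kt$, and
\item each $g^{(B)}$ is set-multilinear over $B$.
\end{itemize}
\end{definition}

\subsubsection*{Factors with a nonzero constant term}

We use a form of the Binet--Minc identity \cite{minc}, which Forbes \cite{forbes} introduced into this subject. For us the important point is the factorial, which vanishes in characteristic $p$ when $|\rho|>p$. A different weakness of products of affine forms in positive characteristic was found by Orzel \cite{orzel}.

\begin{lemma}\label{lem:bm}
Let $f_1,\dots,f_r$ be polynomials with zero constant term. For nonempty $B\subseteq[d]$ put
\begin{equation}\label{eq:lambda}
\lambda_B=\sum_{i=1}^r\ \sum_{\rho\vdash B}(-1)^{|\rho|-1}(|\rho|-1)!\prod_{C\in\rho}(f_i)_C .
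\end{equation}
Then, over every field and for every $S\subseteq[d]$,
\[
\Big(\prod_{i=1}^r(1+f_i)\Big)_S=\sum_{\sigma\vdash S}\ \prod_{B\in\sigma}\lambda_B .
\]
\end{lemma}

\begin{proof}
Both sides are polynomials with integer coefficients in the quantities $(f_i)_C$. So we may treat these quantities as indeterminates and work over $\Q$. Adjoin $z_1,\dots,z_d$ with $z_j^2=0$, write $z^C=\prod_{j\in C}z_j$, and replace $f_i$ by $\sum_{C\neq\emptyset}(f_i)_Cz^C$.

The coefficient of $z^B$ in $f_i^{\,j}$ is $j!\sum_{\rho}\prod_{C\in\rho}(f_i)_C$, where $\rho$ runs over the partitions of $B$ into $j$ blocks. Hence the formal logarithm satisfies $\sum_i\log(1+f_i)=\sum_B\lambda_Bz^B$. By the same count, the coefficient of $z^S$ in the exponential of this sum is $\sum_{\sigma\vdash S}\prod_{B\in\sigma}\lambda_B$.
\end{proof}

\subsubsection*{Thresholds and scales}

Fix the depth $\Gamma$. We define a threshold $D_\ell$ for each layer $\ell$, and a set of scales $\T=\T(\Gamma,k,p)$. Start with $D_0=1$.
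\begin{itemize}
\item If $\ell$ is a sum layer, then $D_\ell=D_{\ell-1}$.
\item If $\ell=1$ is a product layer, then $D_1=k$, and we put $1$ into $\T$.
\item If $\ell\ge2$ is a product layer, then $D_\ell=k\kappa D_{\ell-1}$, and we put $\kappa D_{\ell-1}$ into $\T$. If $k<p$, we put $D_{\ell-1}$ into $\T$ as well.
\end{itemize}
Each scale divides the next, and all of them divide $D_\Gamma$. Moreover,
\begin{equation}\label{eq:m}
D_\Gamma=k^a\kappa^b,\qquad m=|\T|=\begin{cases}\Gamma-1&\text{if }k<p,\\ a&\text{if }k\ge p.\end{cases}
\end{equation}

\begin{lemma}\label{lem:struct}
Let $d>D_\Gamma$, and let $f$ be set-multilinear over $[d]$. Suppose that $f$ has a depth $\Gamma$ circuit of size $s$, and that either the field has characteristic $p$ or the circuit is homogeneous. Then
\[
f=\sum_{g\in\B}g\,h_g,\qquad |\B|\le 2s(2d+1)^d .
\]
Here each $g\in\B$ is $t$-fragmented for some $t\in\T$, and $h_g$ is set-multilinear over the indices not used by $g$.
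\end{lemma}

\begin{proof}
We build $\B$ layer by layer and maintain the following invariant:
\begin{quote}
if $v$ is computed in layer $\ell$ and $|S|>D_\ell$, then $v_S$ lies in the ideal generated by $\B$.
\end{quote}
In layer $0$ these components are zero. Sum layers preserve the invariant. A product gate in layer $1$ computes a multiple of a monomial. So it has at most one nonzero component $v_S$, which is $1$-fragmented if $|S|>k$. In that case we add it to $\B$.

Now let $v=u_1\cdots u_r$ be a product gate in layer $\ell\ge2$, and write $D=D_{\ell-1}$. Order the inputs so that $u_1,\dots,u_z$ are those with zero constant term. For $i>z$ put $f_i=u_i/u_i(0)-1$. For $C\ne\emptyset$, $(f_i)_C$ is a scalar multiple of $(u_i)_C$. Define $\lambda_B$ from these $f_i$ by \eqref{eq:lambda}.

\emph{Step 1: we put $\lambda_B$ into the ideal whenever $|B|>\kappa D$.} In a homogeneous circuit every $f_i$ is zero, and there is nothing to do. Otherwise consider a term of \eqref{eq:lambda}. If $\rho$ has a block larger than $D$, the term is in the ideal by induction. If not, then $|\rho|>\kappa$. When $k\ge p$, this means $|\rho|>p$, so the coefficient $(|\rho|-1)!$ is zero. When $k<p$, we have $|B|>kD$ and $D\in\T$. The product $\prod_{C\in\rho}(f_i)_C$ is then $D$-fragmented, and we add it to $\B$.

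\emph{Step 2: we put $v_S$ into the ideal whenever $|S|>k\kappa D$.} By Lemma~\ref{lem:bm}, $v_S$ is a scalar multiple of
\[
\sum\ (u_1)_{C_1}\cdots(u_z)_{C_z}\prod_{B\in\sigma}\lambda_B ,
\]
where the sum is over all ways to partition $S$ into nonempty sets $C_1,\dots,C_z$ and a family $\sigma$ of further blocks. If one of these sets is larger than $\kappa D$, its factor is in the ideal, by induction or by Step~1. Otherwise the term is $\kappa D$-fragmented, and we add it to $\B$.

It remains to count. In Step 1, each edge into a product gate contributes at most one polynomial for each family $\rho$ of disjoint subsets of $[d]$. There are at most $(d+1)^d$ such families. In Step 2, there are no terms unless $z\le d$. A term is determined by the map $[d]\to\{0,\dots,2d\}$ that sends $C_i$ to $i$, each $B\in\sigma$ to $d+\min B$, and everything else to $0$. So each product gate contributes at most $(2d+1)^d$ polynomials. This gives the bound on $|\B|$.

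Since $d>D_\Gamma$, the output $f=f_{[d]}$ is in the ideal, say $f=\sum_g g\,h'_g$. Taking the component over $[d]$ on both sides proves the lemma.
\end{proof}

\section{Unbalanced Cuts of the Polynomial Family}\label{sec:cuts}

Consider the wires of $\SAW_{n,d,\T}$. For $U\subseteq[d]$ and $t\in\T$, the \emph{imbalance} $\Phi_t(U)$ is $\omega_t$ times the difference between the number of tails and the number of heads of wires of scale $t$ in $U$. It is additive over disjoint sets. A multiple of $2t$ is the head of $2t-1$ such wires, and every other point is the tail of one. Therefore
\begin{equation}\label{eq:phi}
\Phi_t(U)=\omega_t\big(|U|-2t\,|U\cap2t\mathbb Z|\big).
\end{equation}
Call $U$ \emph{unbalanced} if $|\Phi_t(U)|\ge kw/(8m)$ for some $t\in\T$.

\begin{lemma}\label{lem:unbal}
Let $g$ be $t$-fragmented for some $t\in\T$, and let $h$ be set-multilinear over the indices not used by $g$. Then $\rank_U(gh)\le1$ for some unbalanced set $U$.
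\end{lemma}

\begin{proof}
Let $B$ be a block of $g$, so that $|B|\le t$. If $B$ contains no multiple of $2t$, then $\Phi_t(B)=\omega_t|B|$ by \eqref{eq:phi}. Otherwise $\Phi_t(B)\le\omega_t(|B|-2t)\le-\omega_t|B|$.

The sizes of the blocks sum to more than $kt$. So the blocks of one of these two kinds have total size more than $kt/2$. Let $U$ be their union. Their imbalances have the same sign, so $|\Phi_t(U)|\ge\omega_tkt/2\ge kw/(8m)$ by \eqref{eq:omega}. Every factor of $gh$ is supported inside $U$ or inside its complement, so $\rank_U(gh)\le1$.
\end{proof}

\section{A Pricing Argument}\label{sec:pricing}

We now show that the sawtooth polynomial is not a sum of polynomials that have low rank across unbalanced cuts. Different summands may use different cuts and different scales. The upper bound on the price of a summand uses the construction of \cite[Lemma 5.2]{raz}, which Raz credits to OpenAI.

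\begin{lemma}\label{lem:cuts}
Suppose that $\SAW_{n,d,\T}=\sum_U f^{(U)}$, where $U$ runs over the unbalanced subsets of $[d]$, each $f^{(U)}$ is set-multilinear over $[d]$, and $\rank_U(f^{(U)})\le r$. Then
\[
\log r\ge\frac{kw}{8m}-4d\sqrt{mw}.
\]
\end{lemma}

\begin{proof}
A variable in $X_i$ is a choice of a label for each wire end at $i$. So a set-multilinear polynomial over $[d]$ is a tensor with one index for each end of each wire. For an end $\eta$ of a wire of scale $t$, the index has dimension $2^{\omega(\eta)}$, where $\omega(\eta)=\omega_t$. In this form, $\SAW_{n,d,\T}$ is a tensor product of identity matrices, one for each wire. Let $W$ be the sum of $\omega_t$ over all wires, where $t$ is the scale of the wire. There are at most $d$ wires of each scale, so $W\le dw/2$ by \eqref{eq:omega}.

\emph{The placement.} Let $(\e_t)_{t\in\T}$ be an orthonormal basis of $\R^m$, and let $L=\sqrt w\ge2$. If $\eta$ is an end of a wire of scale $t$, put $v_\eta=\e_t$ for a tail and $v_\eta=-\e_t$ for a head. Place the index $\eta$ at $Lv_\eta$. By items 1 and 3 of Theorem~\ref{thm:price},
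\begin{equation}\label{eq:hard}
H(\SAW_{n,d,\T})=2LW .
\end{equation}
The set of sites is $Y=\{\pm L\e_t:t\in\T\}$, and $\delta(Y)\le\sqrt{2\pi}\,L\,\mathbb E\|\xi\|\le3L\sqrt m$.

\emph{The price of a summand.} Fix $U$, and a scale $t$ with $|\Phi_t(U)|\ge kw/(8m)$. Let $y=\pm\e_t$, with the sign of $\Phi_t(U)$. Write $\eta\in U$ when the end $\eta$ is at a vertex of $U$. The ends of all other scales are orthogonal to $y$, so
\begin{equation}\label{eq:force}
\sum_{\eta\in U}\omega(\eta)\langle v_\eta,y\rangle=|\Phi_t(U)| .
\end{equation}

Write $f^{(U)}=\sum_{c=1}^rA_cB_c$. Let $T$ be the tensor product of the following placed identity matrices:
\begin{itemize}
\item one of dimension $2^{\omega(\eta)}$ between $Lv_\eta$ and $y$, for each end $\eta\in U$;
\item one of dimension $2^{\omega(\eta)}$ between $Lv_\eta$ and $0$, for each other end $\eta$;
\item one of dimension $r$ between $y$ and $0$.
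\end{itemize}
A basis vector at the site $y$ consists of an index $c\in[r]$ and a label for each end in $U$. These labels name a monomial that is set-multilinear over $U$. Apply at $y$ the linear functional that returns the coefficient of this monomial in $A_c$. Do the same at $0$ with the $B_c$. The result is $f^{(U)}$, in the placement above. By items 1, 2 and 3 of Theorem~\ref{thm:price},
\[
H(f^{(U)})\le H(T)=\sum_{\eta\in U}\omega(\eta)\|Lv_\eta-y\|+\sum_{\eta\notin U}\omega(\eta)L+\log r .
\]
For unit vectors $v$ and $y$ we have
\[
\|Lv-y\|\le\frac{L^2+\|Lv-y\|^2}{2L}=L-\langle v,y\rangle+\frac1{2L}.
\]
Also $\sum_\eta\omega(\eta)=2W$. Together with \eqref{eq:force}, this gives
\begin{equation}\label{eq:easy}
H(f^{(U)})\le2LW-\frac{kw}{8m}+\frac WL+\log r .
\end{equation}

\emph{The sum.} There are at most $2^d$ summands. Item 4 of Theorem~\ref{thm:price}, with \eqref{eq:hard} and \eqref{eq:easy}, gives
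\[
\log r\ \ge\ \frac{kw}{8m}-\frac WL-3Ld\sqrt m\ \ge\ \frac{kw}{8m}-\frac{d\sqrt w}2-3d\sqrt{mw}.\qedhere
\]
\end{proof}

In this proof, the rank $r$ is paid for over distance $1$. Only the choice of $U$, which takes $d$ bits, is paid for over distance $L$. This is why the low degree hypothesis is both needed and enough.

\begin{theorem}\label{thm:saw}
Let $\Gamma\ge3$, $k\ge2$, $\T=\T(\Gamma,k,p)$, $m=|\T|$ and $d=2k^a\min(k,p)^b$, and let $\log n\ge d^2$. Every depth $\Gamma$ circuit for $\SAW_{n,d,\T}$ over a field of characteristic $p$ has size at least
\[
n^{\frac k{8m}-6\sqrt m}.
\]
The same bound holds for homogeneous depth $\Gamma$ circuits over any field.
\end{theorem}

\begin{proof}
We have $d=2D_\Gamma$, which is a multiple of $2t$ for every $t\in\T$. So the polynomial is defined, and Lemma~\ref{lem:struct} applies to a circuit of size $s$ for it. By Lemma~\ref{lem:unbal}, each term $g\,h_g$ has rank at most one across some unbalanced set. Group the terms by this set, and apply Lemma~\ref{lem:cuts} with $r=2s(2d+1)^d$. Since $\log(2(2d+1)^d)\le2d^2\le2w$ and $d\le\sqrt w$, we obtain
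\[
\log s\ge w\Big(\frac k{8m}-4\sqrt m-2\Big).\qedhere
\]
\end{proof}

\subsubsection*{Fixing the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n^\theta$ be the size of a depth $\Gamma$ circuit for $\IMM_{n,d}$. Then $\theta\ge1$, which settles the case $E<4$. Otherwise let $k=\lfloor E/2\rfloor$, so that $k\ge\max(2,E/4)$. We have
\[
d_0:=2k^a\min(k,p)^b\le E^a\min(E,p)^b=d .
\]
By Proposition~\ref{prop:saw}, a substitution turns the circuit into one for $\SAW_{n,d_0,\T}$, where $\T=\T(\Gamma,k,p)$. Since $m\le\Gamma$, Theorem~\ref{thm:saw} gives
\[
\frac k{8\Gamma}\le\theta+6\sqrt\Gamma\le7\sqrt\Gamma\,\theta .
\]
Hence $\theta\ge k/(56\,\Gamma^{3/2})\ge E/(224\,\Gamma^{3/2})$.
\end{proof}

\section{Upper Bounds and the Depth Hierarchy}\label{sec:upper}

The first lemma is the expansion argument of \cite{cksv}. Let $\G$ and $s_0$ be as in Theorem~\ref{thm:vsbr}.

\begin{lemma}\label{lem:expand}
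Let $K,h\ge1$ be integers. Every member of $\G$ of degree at most $Kh$ is a linear combination of at most $s_0^{8K}$ products, each of at most $33K$ members of $\G$ of degree at most $h$.
\end{lemma}

\begin{proof}
As long as some product has a factor of degree $h'>h$, expand that factor by Theorem~\ref{thm:vsbr}. In each resulting product, the largest new factor has degree between $h'/5$ and $h'/2$. So the second largest has degree at least $h'/8$. The number of factors of degree greater than $h/8$ therefore increases, and it is always less than $8K$. Each product thus undergoes at most $8K$ expansions, each of which adds at most four factors.
\end{proof}

The second lemma is a variant of the main step of \cite{gkks}. The characteristic limits only the fan-in of the inner products.

\begin{lemma}\label{lem:chasm}
Let $\F$ be infinite and $2\le\tau<p$. Suppose that each of $Q_1,\dots,Q_K$ is a linear combination of at most $M$ products of at most $\tau$ polynomials from a set $\G'$. Then $Q_1\cdots Q_K$ is a linear combination of $(2^{K+\tau}M)^{O(1)}$ products, each of $(2^{K+\tau}M)^{O(1)}$ affine combinations of members of $\G'$.
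\end{lemma}

\begin{proof}
Pad each product with ones to exactly $\tau$ factors, and absorb its coefficient into one of them. The identity
\[
\tau!\,y_1\cdots y_\tau=\sum_{A\subseteq[\tau]}(-1)^{\tau-|A|}\Big(\sum_{j\in A}y_j\Big)^\tau
\]
gives $\tau!\,Q_i=\sum_{j\le2^\tau M}\epsilon_{ij}\ell_{ij}^\tau$. Here $\epsilon_{ij}=\pm1$, and the $\ell_{ij}$ are affine combinations of members of $\G'$. Put
\[
G_i(z)=\prod_j\big(1+\epsilon_{ij}z^\tau\ell_{ij}^\tau\big)=1+\tau!\,Q_iz^\tau+O(z^{2\tau}).
\]
Then $(\tau!)^KQ_1\cdots Q_K$ is the coefficient of $z^{K\tau}$ in
\[
\prod_{i=1}^K(G_i-1)=\sum_{I\subseteq[K]}(-1)^{K-|I|}\prod_{i\in I}G_i ,
\]
and $\tau!\ne0$ in $\F$.

Since $p$ does not divide $2\tau$, there is a primitive $2\tau$th root of unity $\zeta\in\overline\F$. The product of $1-\zeta^cy$ over the even $c\in[0,2\tau)$ is $1-y^\tau$, and over the odd $c$ it is $1+y^\tau$. So $\prod_{i\in I}G_i=R_I(\zeta,z)$, where $R_I(u,z)$ is a product of at most $\tau K2^\tau M$ factors of the form $1-u^cz\ell_{ij}$ with $c<2\tau$.

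Interpolate $R_I$ in $u$ and $z$ on a grid in $\F^2$ with $(2^{K+\tau}M)^{O(1)}$ points. This writes $Q_1\cdots Q_K$ as an $\F(\zeta)$-linear combination of the products $R_I(u_0,z_0)$. These products, and $Q_1\cdots Q_K$ itself, are defined over $\F$. To finish, apply to the coefficients an $\F$-linear map $\F(\zeta)\to\F$ that fixes $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
If $\F$ is infinite, take
\[
k=\lceil66E\rceil,\qquad \tau=\max\big\{1,\ \min(k,\lfloor(p-1)/33\rfloor)\big\}.
\]
Then $\tau\ge\min(k,p)/66$, and either $\tau=1$ or $33\tau<p$. Since $a\ge b$, we get $k^a\tau^b\ge E^a\min(E,p)^b=d$. For the claim about arbitrary fields, take $k=\lceil d^{1/a}\rceil$ and $\tau=1$. Again $k^a\tau^b\ge d$.

We build the circuit from the bottom, so that each sum layer computes all members of $\G$ up to some degree $h$. If $\Gamma$ is odd, layer $1$ computes those of degree at most $1$. If $\Gamma$ is even, layer $2$ computes those of degree at most $k$, as sums of $s^{O(k)}$ monomials.

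Suppose that the current top layer reaches degree $h$. Apply Lemma~\ref{lem:expand} with $K=k$, and then with $K=\tau$. Each member of degree at most $k\tau h$ becomes a linear combination of $s^{O(k)}$ products of at most $33k$ factors. Each factor is a linear combination of $s^{O(\tau)}$ products of at most $33\tau$ members of degree at most $h$. By Lemma~\ref{lem:chasm}, this is a $\Sigma\Pi\Sigma$ expression of size $s^{O(k)}$ in the members of degree at most $h$. If $\tau=1$, the first application of Lemma~\ref{lem:expand} already gives such an expression.

Merge the bottom sums of these expressions into the current top layer. The depth grows by two, and the degree reached grows by a factor of $k\tau$. Every product layer has $s^{O(k)}$ gates, so each step adds $s^{O(k)}$ edges. At depth $\Gamma$ we reach degree $k^a\tau^b\ge d$, and one gate in the top layer can add up the homogeneous components of $f$.
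\end{proof}

\begin{lemma}\label{lem:easy}
In characteristic zero, $\SAW_{n,d,\T}$ has a circuit of depth $m+2$ and size $n^{O(1)}$.
\end{lemma}

\begin{proof}
The formula of Proposition~\ref{prop:saw} consists of $m+1$ blocks of the form $\Sigma\Pi$. It has size $n^{O(1)}$ and product fan-in at most $d\le\log n$. Pair the blocks from the top. By Lemma~\ref{lem:chasm}, with $K,\tau\le d$, each pair can be replaced by a $\Sigma\Pi\Sigma$ block of size $n^{O(1)}$. Now merge adjacent sum layers. If $m+1$ is even, the depth is $1+(m+1)$. If $m+1$ is odd, the bottom block is left unpaired, and the depth is $2+m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hier}]
For large $n$, take the largest $k$ with $d=2k^a\min(k,p)^b\le\sqrt{\log n}$. Then $d=\Theta(\sqrt{\log n})$ and $k\le E\le2k$. Let $\T=\T(\Gamma,k,p)$. By Theorem~\ref{thm:saw}, $\SAW_{n,d,\T}$ needs size $n^{\Omega(E)}$ at depth $\Gamma$.

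In characteristic zero, $m=\Gamma-1$ by \eqref{eq:m}, and Lemma~\ref{lem:easy} gives polynomial size at depth $\Gamma+1$. In characteristic $p$ we have $k\ge p$ for large $n$, so $m=a$. If $\Gamma$ is odd, Proposition~\ref{prop:saw} gives polynomial size at depth $2a+2=\Gamma+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Take the family from the previous proof for the odd depth $2\Gamma-3$ and the prime $p$. For large $n$ it has $m=\Gamma-2$ scales. Lemma~\ref{lem:easy} gives depth $m+2=\Gamma$ over $\Q$. Proposition~\ref{prop:saw} gives homogeneous formulas of depth $2m+2=2\Gamma-2$ over every field. Both lower bounds follow from Theorem~\ref{thm:saw}, since $k$ tends to infinity with $n$.
\end{proof}

\section{Conclusion}\label{sec:concl}

For degrees up to $\sqrt{\log n}$, the cost of reducing to any constant depth is now known up to a constant factor in the exponent. The main open problem is to prove the same bounds when $d=n^{\Omega(1)}$. The essential use of low degree is in absorbing the term $4d\sqrt{mw}$ in Lemma~\ref{lem:cuts}, and removing that term seems to need a new idea.

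A second problem concerns prime fields $\F_p$ with $p$ growing with $d$. Theorem~\ref{thm:main} applies to them, but they are too small for the interpolation in Lemma~\ref{lem:chasm}. We do not know the right exponent there.

\end{document}
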